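# Freyd's generating hypothesis with coefficients in finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freyd conjectured that stable homotopy groups detect maps between finite spectra. We prove that the groups $\pi_n(BG_+\wedge X)$ do so, for one explicit degree $n$ and $G$ ranging over finite groups. After $p$-completion, stable maps are exactly the morphisms of the resulting global Mackey functors. It follows that the generating hypothesis is true when the sphere is replaced by the classifying spaces of the symmetric groups. We also show that the hypothesis is false over the spherical Witt vectors of every perfect field that is not algebraic over $\mathbb F_p$. It is true over $\mathbb E_\infty$-rings that agree with the sphere in any given range of degrees and chromatic heights, and the same construction proves a conjecture of Shepperson and Strickland. Freyd's original conjecture is not settled here.

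## 1. Introduction

### 1.1 Previous results

A *ghost* is a map that induces zero on all homotopy groups. Freyd's generating hypothesis [Fr] says that every ghost between finite spectra is null. Freyd showed that it would make $\pi_*$ fully faithful, so that finite spectra would be classified by their homotopy modules. In the $p$-adic form it would also make these modules injective [Fr, Ho].

The conjecture is open. The best positive result I know is due to Devinatz [De]: at an odd prime, a ghost from a finite spectrum to the sphere becomes null in the $K$-local sphere.

Its analogues are mostly false. For an ordinary commutative ring, the analogue holds only if the ring is von Neumann regular [Lo]. For the stable module category of a nontrivial $p$-group, it holds only for $C_2$ and $C_3$ [BCCM]. Barthel [Ba] disproved the $K(n)$-local version. Recently Ma and Xu [MX] disproved the versions for $BP_*BP$-comodules and cellular $\mathbb C$-motivic spectra. Ma, Shi, Xu and Zhang [MSXZ] disproved the $G$-equivariant version for every nontrivial finite group.

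Shepperson and Strickland [SS] studied whether a ring resembling $\pi_*S$ can have the properties that Freyd's conjecture predicts. They showed that a connected graded-commutative $\mathbb F_2$-algebra of finite type can be made self-injective by enlarging it in high degrees only. They conjectured the same for rings with $\mathbb Z_p$ in degree zero. They also sought triangulated categories of injective modules over such rings, and obtained only negative results.

### 1.2 New results

Fix a prime $p$. For a space $A$ we write $A_+$ for $\Sigma^\infty_+A$, and we put $[X,Y]_p=\mathbb Z_p\otimes[X,Y]$.

Let $\mathbf B$ be the Burnside category. Its objects are the finite groups, and $\mathbf B(G,H)$ is the Grothendieck group of finite $(H,G)$-bisets with free $H$-action. This group is free on the conjugacy classes of pairs $(K\le G,\ \varphi\colon K\to H)$. There is a standard additive functor $G\mapsto BG_+$, which sends $(K,\varphi)$ to the transfer $BG_+\to BK_+$ followed by $B\varphi$. Let $\mathbf B_p\subset \mathbf B$ be the full subcategory of $p$-groups.

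For a finite spectrum $X$, define an additive functor on $\mathbf B$ (a *global Mackey functor*) by
$$\Pi_nX(G)=\mathbb Z_p\otimes\pi_n(BG_+\wedge X).$$
Its value on the trivial group is $\mathbb Z_p\otimes\pi_nX$.

**Theorem A.** *Let $X$ and $Y$ be finite spectra. Suppose that the cells of $X$ lie in dimensions $a,\dots,b$, and let $n>2b-a$. Then*
$$[X,Y]_p\longrightarrow \operatorname{Hom}_{\mathbf B_p}(\Pi_nX,\Pi_nY)$$
*is a bijection, where the target is the group of natural transformations of functors on $\mathbf B_p$.*

Thus the $p$-adic homotopy category of finite spectra with cells in a given range embeds fully in an abelian category defined by finite group theory alone. Two such spectra are $p$-adically equivalent if and only if their functors $\Pi_n$ are isomorphic. These are the full embedding and the classification that Freyd's conjecture predicts, with $\Pi_n$ in place of $\pi_*$. Only one degree is used, and the ring $\pi_*S$ does not enter.

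**Theorem B.** *Let $f\colon X\to Y$ be an essential map of finite spectra, and let $n$ be as in Theorem A. Then for some $m$ there is a map $x\colon\Sigma^n(B\Sigma_m)_+\to X$ such that $fx$ is essential. Consequently:*

1. *For every $k\geq 0$, the functor $\Omega^{\infty+k}$ from finite spectra to the homotopy category of pointed spaces is faithful.*
2. *Freyd's conjecture holds if and only if, for all $m$, every ghost from $(B\Sigma_m)_+$ to a finite spectrum is null.*

The other two theorems concern the hypothesis without coefficients. For an $\mathbb E_\infty$-ring $R$, let $\mathrm{GH}(R)$ be the statement that every ghost between perfect $R$-modules is null. For the $p$-complete sphere $S_p$, this is the $p$-adic form of Freyd's conjecture.

For a perfect field $k$ of characteristic $p$, let $S_k$ be its ring of spherical Witt vectors [Lu, Example 5.2.7]. This is the unramified extension of $S_p$ with residue field $k$, and $\pi_*S_k=W(k)\otimes\pi_*S$.

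**Theorem C.** *Put $d=8$ if $p=2$, and $d=2p(p-1)^2-1$ if $p$ is odd.*

1. *If $k$ is not algebraic over $\mathbb F_p$, then $\mathrm{GH}(S_k)$ is false. There is an essential ghost $X\to\Sigma X$, where $X$ has just two cells, in dimensions $0$ and $d+1$.*
2. *If $k$ is finite, then $\mathrm{GH}(S_k)$ is equivalent to $\mathrm{GH}(S_p)$.*
3. *There is $\epsilon>0$ with the following property. For all large $r$ there is an ordinary finite spectrum $X$ with $2r$ cells, all in dimensions $0$ and $d+1$, and an essential map $X\to\Sigma X$ that is zero on $\pi_n$ for all $n\le\exp(\epsilon r^{1/3})$.*

By (3), no degree bound like the one in Theorem A can hold for ordinary homotopy groups.

Call an $\mathbb E_\infty$-ring *admissible* if it is connective, its $\pi_0$ is a $\mathbb Z_p$-algebra, and each of its homotopy groups is a finitely generated $\mathbb Z_p$-module. The main example is $S_p$.

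**Theorem D.** *Let $R$ be admissible and let $N,h\ge0$. There is a map of admissible rings $R\to R'$, with an $\mathbb E_\infty$-retraction, such that:*

1. *The map $\pi_nR\to\pi_nR'$ is bijective for $n\le N$ and has finite cokernel for all $n$. The kernel of $\pi_*R'\to\pi_*R$ is a nil ideal.*
2. *The map $L_h^fR\to L_h^fR'$ is an equivalence.*
3. *$\mathrm{GH}(R')$ is true. Moreover, $\pi_*$ is fully faithful on perfect $R'$-modules and takes them to injective $\pi_*R'$-modules.*

The conjecture of Shepperson and Strickland follows, as do the triangulations they sought (Corollary 6.3).

The main step toward Theorem A is a version of the Kan–Thurston theorem in which all mod $p$ homology is seen by the finite quotients of the fundamental group (§2). Theorem B also uses the Segal conjecture. Theorems C and D are independent of §§2–4.

**Conventions.** Homology and cohomology have coefficients in $\mathbb F_p$ unless stated otherwise, and $E^\wedge$ is the $p$-completion of $E$. We use two standard facts [Bo].

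- A bounded below $p$-complete spectrum is $H\mathbb F_p$-local.
- If $W$ is finite and $E$ is bounded below with finitely generated homotopy groups, then $[W,E^\wedge]=[W,E]_p$.

## 2. A profinite Kan–Thurston theorem

In this section, a *space* is a CW complex with finitely many cells in each dimension. It need not be connected. It is *acyclic* if it has the mod $p$ homology of a point.

A *cover* is a surjective covering map with finite fibres. It is *trivial* if it is a product over each component of the base. A map $C'\to C$ *trivializes* a cover of $C$ if the pullback to $C'$ is trivial. Every cover is trivialized by some cover, and the fibre product of two covers is a cover.

**Definition.** A space $A$ is *good* if, for every cover $A'\to A$ and every class $c\in H^n(A')$ with $n\ge1$, there is a cover $A''\to A'$ on which $c$ vanishes.

This is Serre's notion of goodness [Ser, I.2.6], applied to spaces and to a single prime. It is homotopy invariant. A cover of a good space is good. A space with a good cover is also good, as one sees by taking fibre products. Since $H^n(A')$ is finite, a single cover can be chosen to kill all of it.

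**Definition.** A map $g\colon C\to A$ is *separating* if, for every cover $E\to C$, there is a cover $\tilde A\to A$ such that $g^*\tilde A\to C$ trivializes $E$.

Equivalently, for each $c\in C$, every finite index subgroup of $\pi_1(C,c)$ contains the preimage of a finite index subgroup of $\pi_1(A,g(c))$. The following facts are immediate from this description.

- Covers are separating, and composites of separating maps are separating.
- If $hg$ is separating, so is $g$. In particular, a map with a homotopy left inverse is separating.
- If $g$ is separating, so is $g\times\mathrm{id}_Z$ for any space $Z$.

**Lemma 2.1.** *Let $C$ be good and let $g\colon C\to A$ be separating. For every cover $A'\to A$ and every $n\ge1$, there is a cover $A''\to A'$ such that $H^n(g^*A')\to H^n(g^*A'')$ is zero.*

*Proof.* Choose a cover $E\to g^*A'$ that kills $H^n(g^*A')$. Choose a cover $\tilde A\to A$ such that $g^*\tilde A$ trivializes the composite cover $E\to C$. Put $A''=A'\times_A\tilde A$.

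The pullback of $E\to g^*A'$ to $g^*A''$ is a union of components of the trivial cover $E\times_Cg^*A''$, and it surjects onto $g^*A''$. It therefore has a section. So $g^*A''\to g^*A'$ factors through $E$. ∎

**Lemma 2.2.** *Let $A$ be the double mapping cylinder of cellular maps $A_1\leftarrow A_0\to A_2$. If each $A_i$ is good and each map $A_i\to A$ is separating, then $A$ is good.*

*Proof.* Let $A'\to A$ be a cover, let $A_i'$ be its pullback to $A_i$, and let $c\in H^n(A')$. If $n=1$, the $p$-fold cover classified by $c$ kills $c$.

Suppose $n\ge2$. By Lemma 2.1, after passing to a further cover we may assume that $c$ vanishes on $A_1'$ and $A_2'$. Then $c$ is the Mayer–Vietoris coboundary of a class $e\in H^{n-1}(A_0')$. By Lemma 2.1 again, a further cover of $A'$ kills $e$, and hence kills $c$. ∎

Fix a prime $\ell\ne p$. Let $Z=B\mathbb Z/\ell$ be the infinite lens space, with vertex $z$ and $1$-cell $\gamma\colon[0,1]\to Z$. The space $Z$ is acyclic, and it has a contractible $\ell$-fold cover $\tilde Z$.

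**Lemma 2.3.** *Let $U$ be good and acyclic. Let $P$ be good, let $C\subset P$ be a nonempty good subcomplex, and let $g\colon P\to U$ be a cellular map such that $g$ and $g|_C$ are separating. Put*
$$U'=U\cup_g(C\times Z),\qquad D=P\cup(C\times[0,1])\cup_gU .$$
*In $U'$ we identify $(c,z)$ with $g(c)$. In $D$ we identify $(c,0)$ with $c$ and $(c,1)$ with $g(c)$. Define $g'\colon D\to U'$ to be $g$ on $P$, the identity on $U$, and $(c,s)\mapsto(c,\gamma(s))$ on the cylinder. Then:*

1. *$U'$ is good and acyclic, and it retracts onto $U$;*
2. *$D$ is good;*
3. *$g'$ is separating.*

*Proof.* (1) A retraction $r\colon U'\to U$ is given by $r(c,w)=g(c)$. The quotient $U'/U$ is $(C\times Z)/(C\times\{z\})$, which has zero reduced homology. So $U'$ is acyclic.

Up to homotopy, $U'$ is the double mapping cylinder of $U\leftarrow C\to C\times Z$. The space $C\times Z$ is good because its cover $C\times\tilde Z\simeq C$ is good. The maps $U\to U'$ and $C\to U'$ are separating because their composites with $r$ are. The map $C\times Z\to U'$ is separating because its composite with the evident map $U'\to U\times Z$ is $g|_C\times\mathrm{id}$. Now apply Lemma 2.2.

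(2) The map $rg'\colon D\to U$ restricts to separating maps on $P$, $C$ and $U$. So Lemma 2.2 applies again.

(3) Let $E\to D$ be a cover. By adding trivial sheets over some components, we may assume that it has a constant number $e$ of sheets. Choose a cover $\tilde U\to U$ that trivializes $E|_U$ and whose pullback along $g$ trivializes $E|_P$. Pulling $\tilde U$ back along $rg'$ and along $r$ gives covers
$$\tilde D=\tilde P\cup(\tilde C\times[0,1])\cup\tilde U\quad\text{of }D,\qquad \tilde U'=\tilde U\cup(\tilde C\times Z)\quad\text{of }U'.$$

Let $\tilde C_i$, for $i\in I$, be the components of $\tilde C$. Let $\Theta$ be the graph with two vertices $0$ and $1$, joined by one edge for each $i\in I$. Let $V=\bigvee_{i\in I}Z$. There is a commutative square
$$\begin{array}{ccc}\tilde D&\longrightarrow&\tilde U'\\ \downarrow&&\downarrow\\ \Theta&\xrightarrow{\ \theta\ }&V.\end{array}$$
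The top map covers $g'$. The left map collapses $\tilde P$ to $0$ and $\tilde U$ to $1$, and projects $\tilde C_i\times[0,1]$ onto the $i$th edge. The right map collapses $\tilde U$ to the wedge point and projects $\tilde C_i\times Z$ onto the $i$th summand. The map $\theta$ sends the $i$th edge along $\gamma$ in the $i$th summand.

We claim that $\theta$ is separating. Let $\tilde V\to V$ be the pullback of $\tilde Z$ along the fold map $V\to Z$. It consists of $|I|$ copies of $\tilde Z$, glued along the $\ell$ points over $z$. A lift $\tilde\gamma$ of $\gamma$ has distinct endpoints and determines a lift $\tilde\theta\colon\Theta\to\tilde V$.

Choose a map $\tilde Z\to[0,1]$ that sends $\tilde\gamma(0)$ to $0$ and the other points over $z$ to $1$. Use it to send the $i$th copy of $\tilde Z$ to the $i$th edge of $\Theta$. The composite $\Theta\to\tilde V\to\Theta$ fixes the vertices and preserves each edge, so it is homotopic to the identity. Hence $\tilde\theta$ is separating, and so is $\theta$.

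The pullback of $E$ to $\tilde D$ is trivial over $\tilde P$ and over $\tilde U$. Choose trivializations there. Parallel transport across the cylinder then gives a locally constant function $\tilde C\to\Sigma_e$, that is, one permutation for each $i\in I$. So this cover of $\tilde D$ is pulled back from a cover $F$ of $\Theta$.

Choose a cover $V'\to V$ such that $\theta^*V'$ trivializes $F$. Then $\tilde U'\times_VV'\to U'$ is a cover whose pullback along $g'$ trivializes $E$. ∎

**Theorem 2.4.** *For every finite simplicial complex $L$, there are a good space $A$ and a map $t\colon A\to|L|$ that induces an isomorphism on mod $p$ homology.*

*Proof.* We carry an acyclic space through an induction on simplices, as in the proofs of the Kan–Thurston theorem [KT] given in [BDH, Ma]. We construct $t\colon A\to|L|$, a good acyclic space $U$, and a cellular map $g\colon A\to U$ with the following property.

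> For every subcomplex $K\subset L$, the preimage $A_K=t^{-1}|K|$ is a good subcomplex of $A$, the map $A_K\to|K|$ is a homology isomorphism, and $g|_{A_K}$ is separating.

If $L$ has dimension $0$, take $A=|L|$ and let $U$ be a point.

Suppose the data are given for $L$, and let $L'=L\cup\sigma$, where $\dim\sigma\ge1$ and $\partial\sigma\subset L$. Apply Lemma 2.3 with $P=A$ and $C=A_{\partial\sigma}$. This gives $U'$, the space
$$A'=A\cup(C\times[0,1])\cup_gU,$$
and the map $g'\colon A'\to U'$. Let $\hat\sigma$ be the barycentre of $\sigma$. Extend $t$ to $A'$ by $t(c,s)=(1-s)t(c)+s\hat\sigma$ and $t(U)=\hat\sigma$.

Let $K'\subset L'$ be a subcomplex. If $K'\subset L$, then $A'_{K'}=A_{K'}$. The required property holds because $U\to U'$ is separating.

Otherwise $K'=K\cup\sigma$ with $\partial\sigma\subset K\subset L$. Then $A'_{K'}$ is the space $D$ of Lemma 2.3 for $P=A_K$, with the same $C$ and the same $U'$. So it is good, and $g'$ is separating on it. The map $A'_{K'}\to|K'|$ is a map of double mapping cylinders, built from the homology isomorphisms $A_K\to|K|$, $C\to|\partial\sigma|$ and $U\to\{\hat\sigma\}$. It is therefore a homology isomorphism. ∎

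Let $A$ be a connected good space. Its fundamental group is finitely generated, so it has a descending sequence of finite index normal subgroups that is cofinal among all finite index subgroups. Write $G_i$ for the quotients and $q_i\colon A\to BG_i$ for the resulting compatible maps.

**Proposition 2.5.** *For every finite spectrum $W$, the maps $q_i$ induce an isomorphism*
$$[W,A_+]_p\cong\varprojlim_i\,[W,(BG_i)_+]_p .$$

*Proof.* Let $A_i\to A$ be the regular cover with group $G_i$. By goodness, for each $i$ and each $t>0$ the map $H^t(A_i)\to H^t(A_j)$ is zero for large $j$. So the colimit of the spectral sequences
$$H^s(G_i;H^t(A_i))\Rightarrow H^{s+t}(A)$$
is concentrated on the line $t=0$. Thus $\varinjlim H^*(BG_i)\cong H^*(A)$. Dually, $H_*(A)\cong\varprojlim H_*(BG_i)$.

Put $T=\operatorname{holim}_i(BG_i)_+^\wedge$. This spectrum is bounded below and $p$-complete. Since $H\mathbb F_p$ has finitely many cells in each dimension, smashing with it commutes with products of uniformly bounded below spectra. It therefore commutes with this homotopy limit. The groups $H_n(BG_i)$ are finite, so the Milnor sequence gives $H_*T=\varprojlim H_*(BG_i)$. Hence $A_+^\wedge\to T$ is a homology isomorphism, and so an equivalence.

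Finally, apply the Milnor sequence to $[W,T]$. Its $\varprojlim^1$ term vanishes, because the groups involved are finitely generated $\mathbb Z_p$-modules and hence compact. ∎

## 3. Proof of Theorem A

Call a stable map $BG_+\to BH_+$ *algebraic* if it comes from $\mathbf B(G,H)$.

We use the Barratt–Priddy–Quillen–Segal theorem in its plus-construction form [BP, Seg, MS, RW]. For a finite group $H$, there is a map
$$\iota_H\colon\mathbb Z\times B(H\wr\Sigma_\infty)\to\Omega^\infty(BH_+)$$
whose homotopy fibres are integrally acyclic.

The restriction of $\iota_H$ to $\{k\}\times B(H\wr\Sigma_m)$ is adjoint to an algebraic map. Indeed, for $k=m$ the adjoint is the transfer to the subgroup $H\times(H\wr\Sigma_{m-1})$, followed by the projection to $H$ (see [KP] or [Ad, Chapter 4]). For general $k$ one adds $k-m$ times the map induced by the trivial homomorphism.

**Lemma 3.1.** *Let $L$ be a connected finite complex, and let $u_j\colon L_+\to(BH_j)_+$ be finitely many stable maps, with each $H_j$ finite. Then there are*

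- *a connected good space $A$ and a map $t\colon A\to L$,*
- *a class $s\in[L_+,A_+]_p$ with $ts=\mathrm{id}$,*
- *an index $i$ and algebraic maps $b_j\colon(BG_i)_+\to(BH_j)_+$,*

*such that $u_jt=b_jq_i$ for all $j$.*

*Proof.* Take the homotopy pullback of $\prod_j\iota_{H_j}$ along the map $L\to\prod_j\Omega^\infty((BH_j)_+)$ adjoint to the $u_j$. Let $L'$ be a CW model for it, possibly with infinitely many cells in each dimension.

The map $L'\to L$ has integrally acyclic homotopy fibres. So $L'$ is connected and $L'_+\to L_+$ is a stable equivalence. Since $L_+$ is finite, the inverse equivalence factors through $L''_+$ for some connected finite subcomplex $L''\subset L'$. Thus $L''_+\to L_+$ has a stable section.

By compactness, each map $L''\to\mathbb Z\times B(H_j\wr\Sigma_\infty)$ factors through some $\{k_j\}\times B(H_j\wr\Sigma_{m_j})$. So the restriction of $u_j$ to $L''_+$ is a map of spaces $L''\to B(H_j\wr\Sigma_{m_j})$ followed by an algebraic map.

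Apply Theorem 2.4 to a finite simplicial complex homotopy equivalent to $L''$. This gives a connected good space $A$ and a map $A\to L''$ that is a stable equivalence after $p$-completion. Let $t$ be the composite $A\to L''\to L$. The stable section above gives $s$.

Finally, any map from $A$ to the classifying space of a finite group factors up to homotopy through $q_i$ for all large $i$. This gives the maps $b_j$. ∎

For a finite spectrum $W$, define a functor on $\mathbf B$ by $M_W(G)=[W,BG_+]_p$.

**Proposition 3.2.** *Let $L$ be a connected finite complex and let $W$ be a finite spectrum. Then precomposition gives a bijection*
$$[W,L_+]_p\to\operatorname{Hom}_{\mathbf B}(M_{L_+},M_W).$$

*Proof.* Suppose that $\varphi\in[W,L_+]_p$ induces zero. Take $A$, $t$ and $s$ from Lemma 3.1, applied to the empty family. Each $q_is$ lies in $M_{L_+}(G_i)$, so $q_is\varphi=0$ for all $i$. By Proposition 2.5 we have $s\varphi=0$. Hence $\varphi=ts\varphi=0$.

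Now let $\eta\colon M_{L_+}\to M_W$ be a natural transformation. For each stable map $u\colon L_+\to BH_+$, put
$$\Phi_u=\{\varphi\in[W,L_+]_p:\ u\varphi=\eta(u)\}.$$
These are closed subsets of the compact group $[W,L_+]_p$. We show that any finitely many of them have a common point.

Given $u_1,\dots,u_r$, take the data of Lemma 3.1. By naturality, the classes $\eta(q_ls)\in M_W(G_l)$ are compatible as $l$ varies. By Proposition 2.5 there is $x\in[W,A_+]_p$ with $q_lx=\eta(q_ls)$ for all $l$. Then
$$u_j(tx)=b_jq_ix=b_j\,\eta(q_is)=\eta(b_jq_is)=\eta(u_jts)=\eta(u_j).$$
So $tx$ lies in every $\Phi_{u_j}$.

By compactness, some $\varphi$ lies in all the sets $\Phi_u$. Thus $\eta$ agrees with precomposition by $\varphi$ on the image of $[L_+,BH_+]$, which is dense in $M_{L_+}(H)$. Additive maps between finitely generated $\mathbb Z_p$-modules are continuous, so the two agree everywhere. ∎

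**Lemma 3.3.** *For finite spectra $K$ and $W$, restriction gives a bijection*
$$\operatorname{Hom}_{\mathbf B}(M_K,M_W)\to\operatorname{Hom}_{\mathbf B_p}(M_K,M_W).$$

*Proof.* Let $P$ be a Sylow $p$-subgroup of $G$. The composite of the transfer and the inclusion, $BG_+\to BP_+\to BG_+$, acts on homology as the index of $P$. It is therefore a $p$-adic equivalence. So for $M=M_K$ or $M_W$, the map $\mathrm{tr}\colon M(G)\to M(P)$ is injective and the map $\mathrm{inc}\colon M(P)\to M(G)$ is surjective. In particular, restriction is injective.

Let $\eta$ be natural on $\mathbf B_p$. Suppose that $\sum_j b_jy_j=0$, where the $P_j$ are $p$-groups, $y_j\in M_K(P_j)$ and $b_j\in\mathbf B(P_j,G)$. Each $\mathrm{tr}\circ b_j$ is a morphism of $\mathbf B_p$, so
$$\mathrm{tr}\Big(\sum_j b_j\eta(y_j)\Big)=\eta\Big(\mathrm{tr}\sum_j b_jy_j\Big)=0 .$$
Hence $\sum_j b_j\eta(y_j)=0$. Every element of $M_K(G)$ has the form $\sum_j b_jy_j$. So the rule $\sum_j b_jy_j\mapsto\sum_j b_j\eta(y_j)$ is well defined, and it is a natural extension of $\eta$ to $\mathbf B$. ∎

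*Proof of Theorem A.* Write $D$ for Spanier–Whitehead duality, and put $K=\Sigma^nDX$ and $W=\Sigma^nDY$. Then $\Pi_nX=M_K$, $\Pi_nY=M_W$ and $[X,Y]_p=[W,K]_p$.

Put $c=n-b$. Since $n>2b-a$, we have $c\ge1$, and the cells of $K$ lie in dimensions $c,\dots,2c-1$. By the Freudenthal suspension theorem, $K\simeq\Sigma^\infty L$ for a connected finite pointed complex $L$. So $K$ is a retract of $L_+$.

The map $[W,K]_p\to\operatorname{Hom}_{\mathbf B}(M_K,M_W)$ is therefore a retract of the bijection in Proposition 3.2, and so is a bijection. Lemma 3.3 completes the proof. ∎

## 4. Proof of Theorem B

We use the Segal conjecture, proved by Carlsson [Ca], in the following form (see [Ra]). For every finite group $\Gamma$,
$$F(B\Gamma_+,S_p)\simeq\bigvee_{(Q)}\big(B(N_\Gamma Q/Q)\big)_+^\wedge, \tag{4.1}$$
where $Q$ runs over the conjugacy classes of $p$-subgroups of $\Gamma$.

**Lemma 4.1.** *Every finite group $G$ is a retract of $N_{\Sigma_m}Q/Q$ for some $m$ and some $p$-subgroup $Q\le\Sigma_m$.*

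*Proof.* Put $r=|G|$, $U=\mathbb F_p[G]$ and $V=U^r$. The group $G_0=\mathbb F_p^\times\times G$ acts faithfully on $U$, and diagonally on $V$.

Suppose that $\sigma\in GL(V)$ sends every line to a line in the same $G$-orbit. Then $\sigma v\in G_0v$ for all $v\in V$. So $\sigma$ preserves each summand $U$ and the diagonal copy of $U$. It therefore has the form $\sigma_0\oplus\dots\oplus\sigma_0$. Taking $v=(e_1,\dots,e_r)$ for a basis $e_1,\dots,e_r$ of $U$ shows that $\sigma\in G_0$.

For each line $\lambda\subset V$ choose an integer $m_\lambda>0$, so that $m_\lambda=m_{\lambda'}$ exactly when $\lambda$ and $\lambda'$ lie in the same $G$-orbit. The dual space $Q=V^*$ acts faithfully, by translations, on the set
$$\Omega=\coprod_\lambda\lambda^*\times\{1,\dots,m_\lambda\}.$$
Let $N$ be the normalizer of $Q$ in the symmetric group of $\Omega$. Conjugation gives a homomorphism $N/Q\to GL(Q)\cong GL(V)$.

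The integer $m_\lambda$ is the number of $Q$-orbits with stabilizer $\lambda^\perp$. So the image of this homomorphism preserves the function $\lambda\mapsto m_\lambda$, and therefore lies in $G_0$. Conversely, $G_0$ acts on $\Omega$ through the isomorphisms $\lambda^*\to(g\lambda)^*$. This action normalizes $Q$ and induces the given action on $V$. Hence $G_0$ is a retract of $N/Q$, and so is $G$. ∎

*Proof of Theorem B.* The group $[X,Y]$ is finitely generated, so we can choose $p$ such that $f\neq0$ in $[X,Y]_p$. By Theorem A there is a $p$-group $G$ such that $BG_+^\wedge\wedge f$ is nonzero on $\pi_n$.

By Lemma 4.1 and (4.1), $BG_+^\wedge$ is a retract of $E=F((B\Sigma_m)_+,S_p)$ for some $m$. So $E\wedge f$ is nonzero on $\pi_n$. For finite $X$ there is a natural isomorphism
$$\pi_n(E\wedge X)\cong[\Sigma^n(B\Sigma_m)_+,X^\wedge]=(\mathbb Z_p\otimes\pi_nX)\oplus[\Sigma^n\Sigma^\infty B\Sigma_m,X^\wedge].$$

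If $f$ is nonzero on the first summand, then it is nonzero on $\pi_nX$ and we are done. Otherwise it is nonzero on some element of the second summand. That element lifts to a map into $X$, because $\Sigma^\infty B\Sigma_m$ is rationally trivial and the map from $X$ to the product of its completions at all primes has rational fibre. This gives $x$.

For (1), suppose that $\Omega^{\infty+k}f$ is null. Then $f$ induces zero on $[\Sigma^n(B\Sigma_m)_+,-]$ for all $m$ and all $n\ge k$. So $f=0$. Applying this to differences of maps gives faithfulness.

For (2), suppose that all ghosts from the spectra $(B\Sigma_m)_+$ to finite spectra are null. If $f$ is a ghost, then every $fx$ is a ghost and hence null. So $f=0$.

Conversely, assume Freyd's conjecture, and let $\Sigma^\infty B\Sigma_m\to Y$ be a ghost with $Y$ finite. It is null on each finite skeleton. The groups $[\Sigma\Sigma^\infty B\Sigma_m^{(j)},Y]$ are finite for large $j$, so the Milnor sequence shows that the ghost is null. A ghost is also null on the remaining summand $S^0$ of $(B\Sigma_m)_+$. ∎

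## 5. Proof of Theorem C

The group $\pi_dS$ contains linearly independent elements $u,v$ of order $p$. For $p=2$ we have $\pi_8S\cong(\mathbb Z/2)^2$ [To2]. For odd $p$, the $p$-primary part of $\pi_dS$ is $\mathbb Z/p^2\oplus\mathbb Z/p$, generated by the image of $J$ and $\alpha_1\beta_1^{p-1}$ [To1].

Let $V_m=\pi_mS/p$, and let $V'_m$ be the subgroup of $\pi_{m+d}S$ killed by $p$. Multiplication by $u$ and by $v$ gives linear maps $V_m\to V_m'$ between finite-dimensional $\mathbb F_p$-vector spaces.

Call $\lambda\in k$ *regular in degree $m$* if the rank of $u+\lambda v\colon k\otimes V_m\to k\otimes V'_m$ equals the rank of $u+tv$ over $\mathbb F_p(t)$. The irregular values are roots of a fixed nonzero minor of $u+tv$, which is a polynomial over $\mathbb F_p$ of degree at most $\dim V_m$. So they are algebraic over $\mathbb F_p$, and there are at most $\dim V_m$ of them.

**Lemma 5.1.** *Let $\lambda$ be regular in degree $m$, and let $x\in k\otimes V_m$ satisfy $(u+\lambda v)x=0$. Then $vx\in(u+\lambda v)(k\otimes V_m)$.*

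*Proof.* Put $u+tv$ in Smith normal form over $k[t]$. Regularity says that no nonzero diagonal entry vanishes at $\lambda$. So $x=x(\lambda)$ for some $x(t)\in k[t]\otimes V_m$ with $(u+tv)x(t)=0$. Differentiating and setting $t=\lambda$ gives $vx=-(u+\lambda v)x'(\lambda)$. ∎

*Proof of (1).* Choose $\lambda\in k$ transcendental over $\mathbb F_p$, and a lift $\tilde\lambda\in W(k)$. Put $R=S_k$ and $c=u+\tilde\lambda v\in\pi_dR$. Form the cofibre sequence
$$\Sigma^dR\xrightarrow{c}R\xrightarrow{i}X\xrightarrow{q}\Sigma^{d+1}R,$$
and define
$$\kappa\colon X\xrightarrow{q}\Sigma^{d+1}R\xrightarrow{v}\Sigma R\xrightarrow{i}\Sigma X .$$
(An equivariant ghost of this shape appears in [MSXZ], where the ghost property comes from the group action.)

We first show that $\kappa$ is a ghost. Let $\xi\in\pi_{m+d+1}X$ and $x=q\xi\in\pi_mR$, so that $cx=0$. Multiplication by $c$ and by $v$ both factor as
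$$\pi_mR\twoheadrightarrow k\otimes V_m\to k\otimes V_m'\hookrightarrow\pi_{m+d}R.$$
The element $\lambda$ is regular in every degree, so Lemma 5.1 gives $vx\in c\,\pi_mR$. Hence $\kappa\xi=\pm i(vx)=0$.

Now suppose that $\kappa$ is null. By exactness, $iv=y\circ c$ for some $y\in\pi_0X=W(k)\cdot i$. The kernel of $i\colon\pi_dR\to\pi_dX$ is $W(k)c$, so $v\in W(k)c$. This is impossible, since $u$ and $v$ are linearly independent over $k$. ∎

The same argument, with $\pi_*(BG_+)$ in place of $\pi_*S$, shows that $BG_+\wedge\kappa$ is a ghost for every finite $G$. So the analogue of Theorem A is also false over this $S_k$.

*Proof of (2).* For finite $k$, the algebra $S_k$ is finite étale over $S_p$. It is therefore a finite free $S_p$-module, and the multiplication $S_k\otimes_{S_p}S_k\to S_k$ has a bimodule section.

If $f$ is a ghost between perfect $S_p$-modules, then $S_k\otimes_{S_p}f$ is a ghost, and its underlying map is a sum of copies of $f$. So $\mathrm{GH}(S_k)$ implies $\mathrm{GH}(S_p)$.

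If $f$ is a ghost between perfect $S_k$-modules, then $\mathrm{GH}(S_p)$ makes it null over $S_p$. The bimodule section exhibits $f$ as an $S_k$-linear retract of $S_k\otimes_{S_p}f$. So $f$ is null over $S_k$. ∎

*Proof of (3).* Burklund and Senger [Bu] proved that $\dim V_m\le\exp(O((\log m)^3))$. For large $r$, at least $p^r/2$ elements of $\mathbb F_{p^r}$ have degree $r$ over $\mathbb F_p$. Hence, for a sufficiently small $\epsilon>0$ and all large $r$, some $\lambda$ of degree $r$ is regular in every degree $m\le\exp(\epsilon r^{1/3})$.

Let $P$ be the minimal polynomial of $\lambda$, and let $C\in M_r(\mathbb Z)$ lift its companion matrix. Let $X$ be the cofibre of
$$c=uI+vC\colon\bigvee^rS^d\to\bigvee^rS^0,$$
and put $\kappa=i\circ vI\circ q$ as before. Identify $V_m^r$ with $\mathbb F_p(\lambda)\otimes V_m$, so that $C$ acts as $\lambda$. The argument in (1) shows that $\kappa$ is zero on $\pi_n$ in the stated range.

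If $\kappa$ were null, exactness would give $vI=Ac+cB$ for some $A,B\in M_r(\mathbb Z)$. Compare the coefficients of $u$ and $v$ modulo $p$. This gives $B=-A$ and $AC-CA=I$. Then, modulo $p$,
$$P'(C)=AP(C)-P(C)A=0.$$
This is impossible, because $P$ is the minimal polynomial of $C$ modulo $p$ and $P'\ne0$. ∎

The last construction works for every $\lambda\in\overline{\mathbb F}_p$. So Freyd's conjecture implies that every element of $\overline{\mathbb F}_p$ is irregular in some degree.

## 6. Proof of Theorem D

**Lemma 6.1.** *Let $R$ be admissible, let $Y$ be a perfect $R$-module, and let $Z=\operatorname{colim}Z_\alpha$ be a filtered colimit of $R$-modules. Then $[Z,Y]_R=\varprojlim[Z_\alpha,Y]_R$.*

*Proof.* For an $R$-module $M$, let $IM$ be the $R$-module that represents
$$Z\mapsto\operatorname{Hom}_{\mathbb Z_p}(\pi_0(Z\otimes_RM),\mathbb Q_p/\mathbb Z_p).$$
This functor takes filtered colimits to limits. Each $\pi_nY$ is a finitely generated $\mathbb Z_p$-module, so $Y\to IIY$ is an equivalence by Matlis duality. ∎

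Let $\mathcal F$ be the class of $K(h)$-acyclic finite spectra whose integral homology is $p$-power torsion. It is closed under duality and has countably many homotopy types. It contains a nonzero spectrum [Mit].

Finite localization [Mil] gives a cofibre sequence $C\to S\to L$, in which $C$ is a filtered colimit of members of $\mathcal F$, and $L\wedge F=0$ for all $F\in\mathcal F$. On $p$-local spectra, smashing with $L$ is the functor $L_h^f$. The Künneth theorem gives $H_*L=0$.

**Lemma 6.2.** *Let $f\colon X\to Y$ be an essential map of perfect modules over an admissible ring $R$. Then there is a map $F\to S$, with $F\in\mathcal F$, such that $F\wedge X\to X\to Y$ is essential.*

*Proof.* The mapping spectrum $F_R(X,Y)$ is bounded below and $p$-complete, so it is $H\mathbb F_p$-local. Hence $[L\wedge X,Y]_R=0$, and $C\wedge X\to X\to Y$ is essential. Now apply Lemma 6.1. ∎

For admissible $R$, let $\mathcal T(R)$ be the thick subcategory of $R$-modules generated by the modules $F\wedge R$ with $F\in\mathcal F$. It has countably many generators and its morphism groups are finite. So it has countably many isomorphism classes. If $T\in\mathcal T(R)$, then its $R$-linear dual $T^\vee$ is bounded below, has finite homotopy groups, and satisfies $L\wedge T^\vee=0$.

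*Proof of Theorem D.* **Construction.** Put $R_0=R$. Given $R_j$, choose $T_j\in\mathcal T(R_j)$ and form the trivial square-zero extension
$$R_{j+1}=R_j\oplus\Sigma^{n_j}T_j^\vee .$$
Here $n_j$ is so large that the second summand has no homotopy in degrees at most $N+j$. By a diagonal enumeration, we can choose the $T_j$ with the following property: for every $i$ and every $T\in\mathcal T(R_i)$, there is $j\ge i$ with $T_j\simeq R_j\otimes_{R_i}T$.

Let $R'=\operatorname{colim}R_j$. Each map $R_j\to R'$ has an $\mathbb E_\infty$-retraction. Each homotopy group stabilizes at a finite stage, so $R'$ is admissible. The kernel of $\pi_*R_j\to\pi_*R$ is nilpotent, and the cofibre of $R\to R'$ is $\bigoplus_j\Sigma^{n_j}T_j^\vee$. This proves (1) and (2).

**Faithfulness.** Let $f\colon X\to Y$ be an essential map of perfect $R'$-modules. We show that $f$ is not a ghost. By adding complementary summands, we may assume that $X$ and $Y$ are finite cell modules. By Lemma 6.2, we may then replace $X$ by $F\wedge X$ for some $F\in\mathcal F$.

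Finite cell modules and the maps between them are defined at a finite stage. So $f$ is extended from a map $T\to Y_i$ of $R_i$-modules with $T\in\mathcal T(R_i)$. Choose $j\ge i$ with $T_j\simeq R_j\otimes_{R_i}T$, and let $f_j\colon T_j\to Y_j$ be the extension to $R_j$. It is essential, because $f$ is.

As a map of $R_j$-modules, $f=R'\otimes_{R_j}f_j$ has the retract
$$\Sigma^{n_j}T_j^\vee\otimes_{R_j}f_j\colon\ \Sigma^{n_j}F_{R_j}(T_j,T_j)\longrightarrow\Sigma^{n_j}F_{R_j}(T_j,Y_j).$$
On $\pi_{n_j}$, this sends the identity to $f_j\ne0$. So $f$ is not a ghost, and $\mathrm{GH}(R')$ holds.

**Fullness and injectivity.** This step follows Freyd and Hovey [Fr, Ho]. Let $Y$ be perfect. Every $R'$-module is a filtered colimit of perfect ones. So $\mathrm{GH}(R')$ and Lemma 6.1 show that every ghost into $Y$ is null, whatever its source.

Let $Z$ be any $R'$-module, let $J\subset\pi_*Z$ be a graded submodule, and let $\psi\colon J\to\pi_*Y$ be a module map. Choose a sum $P$ of shifts of $R'$ and a map $e\colon P\to Z$ whose image on homotopy groups is $J$. Realize $\psi e_*$ by a map $e'\colon P\to Y$.

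The restriction of $e'$ to the fibre of $e$ is a ghost, so it is null. Hence $e'=\varphi e$ for some $\varphi\colon Z\to Y$, and $\varphi_*$ extends $\psi$.

Taking $J=\pi_*Z$ gives fullness. Taking $Z$ to be a shift of $R'$ gives the graded Baer criterion for $\pi_*Y$, so $\pi_*Y$ is injective. ∎

A *triangulation structure* on a self-injective graded ring [SS, §12] is a full subcategory of its injective modules together with a triangulation for the usual shift. The subcategory must contain the ring and be closed under finite sums, retracts and shifts.

**Corollary 6.3.** *Let $\Lambda$ be a graded-commutative ring with $\Lambda_n=0$ for $n<0$, $\Lambda_0=\mathbb Z_p$, and $\Lambda_n$ finite for $n>0$. For every $N$ there is an inclusion $\Lambda\subset\Lambda'$ into another such ring, bijective in degrees at most $N$, such that $\Lambda'$ is self-injective and has a triangulation structure.*

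*Proof.* Regard $\Lambda$ as a commutative differential graded ring with zero differential. It determines an admissible $\mathbb E_\infty$-ring $R$ with $\pi_*R=\Lambda$. Apply Theorem D and put $\Lambda'=\pi_*R'$.

By part (3), $\Lambda'$ is self-injective, and $\pi_*$ identifies the homotopy category of perfect $R'$-modules with a full subcategory of injective $\Lambda'$-modules. This category is triangulated and idempotent complete, so it gives a triangulation structure. ∎

The self-injectivity statement is the conjecture that follows Theorem 1.4 of [SS].

## References

[Ad] J. F. Adams, *Infinite Loop Spaces*, Ann. of Math. Studies 90, Princeton, 1978.

[Ba] T. Barthel, *Auslander–Reiten sequences, Brown–Comenetz duality, and the $K(n)$-local generating hypothesis*, arXiv:1603.09181.

[BCCM] D. Benson, S. Chebolu, J. D. Christensen, J. Mináč, *The generating hypothesis for the stable module category of a $p$-group*, J. Algebra 310 (2007).

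[BDH] G. Baumslag, E. Dyer, A. Heller, *The topology of discrete groups*, J. Pure Appl. Algebra 16 (1980).

[Bo] A. K. Bousfield, *The localization of spectra with respect to homology*, Topology 18 (1979).

[BP] M. Barratt, S. Priddy, *On the homology of non-connected monoids and their associated groups*, Comment. Math. Helv. 47 (1972).

[Bu] R. Burklund, *How big are the stable homotopy groups of spheres?*, with an appendix joint with A. Senger, arXiv:2203.00670.

[Ca] G. Carlsson, *Equivariant stable homotopy and Segal's Burnside ring conjecture*, Ann. of Math. 120 (1984).

[De] E. Devinatz, *K-theory and the generating hypothesis*, Amer. J. Math. 112 (1990).

[Fr] P. Freyd, *Stable homotopy*, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966.

[Ho] M. Hovey, *On Freyd's generating hypothesis*, Q. J. Math. 58 (2007).

[KP] D. S. Kahn, S. Priddy, *Applications of the transfer to stable homotopy theory*, Bull. Amer. Math. Soc. 78 (1972).

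[KT] D. Kan, W. Thurston, *Every connected space has the homology of a $K(\pi,1)$*, Topology 15 (1976).

[Lo] K. Lockridge, *The generating hypothesis in the derived category of $R$-modules*, arXiv:math/0511534.

[Lu] J. Lurie, *Elliptic Cohomology II: Orientations*, preprint, 2018.

[Ma] C. R. F. Maunder, *A short proof of a theorem of Kan and Thurston*, Bull. London Math. Soc. 13 (1981).

[Mil] H. Miller, *Finite localizations*, Bol. Soc. Mat. Mexicana 37 (1992).

[Mit] S. Mitchell, *Finite complexes with $A(n)$-free cohomology*, Topology 24 (1985).

[MS] D. McDuff, G. Segal, *Homology fibrations and the "group-completion" theorem*, Invent. Math. 31 (1976).

[MSXZ] S. Ma, X. D. Shi, Z. Xu, S. Zhang, *Equivariant generating hypotheses for finite groups*, arXiv:2609.24390.

[MX] S. Ma, Z. Xu, *Generating hypotheses along the motivic deformation*, arXiv:2609.15253.

[Ra] K. Ragnarsson, *Completion of $G$-spectra and stable maps between classifying spaces*, arXiv:1001.0771.

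[RW] O. Randal-Williams, *"Group-completion", local coefficient systems and perfection*, Q. J. Math. 64 (2013).

[Seg] G. Segal, *Categories and cohomology theories*, Topology 13 (1974).

[Ser] J.-P. Serre, *Galois Cohomology*, Springer, 1997.

[SS] L. Shepperson, N. Strickland, *Large self-injective rings and the generating hypothesis*, arXiv:1206.0137.

[To1] H. Toda, *$p$-primary components of homotopy groups IV*, Mem. Coll. Sci. Univ. Kyoto Ser. A 32 (1959).

[To2] H. Toda, *Composition Methods in Homotopy Groups of Spheres*, Ann. of Math. Studies 49, Princeton, 1962.
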